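# Affine schemes as moduli spaces of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract**

To every affine scheme $Z$ of finite type over $\overline{\mathbf Q}$ we attach a flat family, with base $Z$, of canonical models of surfaces of general type, such that

1) its members are pairwise nonisomorphic, and it is a universal deformation of each of them;

2) every canonical model which is a limit of members is a member.

Thus $Z$, with its scheme structure, is a union of connected components of Gieseker's moduli space. In particular,

i) every connected finite complex has the homotopy type of a connected component;

ii) every connected quasi-projective variety over $\overline{\mathbf Q}$ is, up to an affine bundle, a connected component.

The surfaces are coverings of a ruled surface over a Belyi curve, branched along 63 sections and finitely many fibres.

## 1. Introduction

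Let $S$ be the canonical model of a surface of general type, so that $K_S$ is ample and $S$ has at most rational double points. The canonical models with given $\chi(\mathcal O_S)$ and $K_S^2$ have a quasi-projective coarse moduli scheme [Gie]. We write $\mathfrak M$ for the disjoint union of these schemes. Its connected components correspond to the deformation classes of surfaces, and they are defined over $\overline{\mathbf Q}$.

Which schemes occur as connected components of $\mathfrak M$?

The earlier results are of two kinds.

- Some concern *entire components*. Catanese determined the components formed by surfaces isogenous to a product, and found pairs of them exchanged by complex conjugation [Cat2], [Cat3]. This contradicts the DEF = DIFF speculation, as do the examples of [Man] and [K-K]. The absolute Galois group acts faithfully on the irreducible components [E-V], and on the connected ones [B-C-G], [G-J].
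- Others concern *singularities*. There are everywhere nonreduced components [Cat1] and nonreduced isolated points [B-P]. By Vakil's Murphy's law [Va], every singularity of finite type over $\mathbf Z$ occurs.

Vakil's theorem is local, and holds up to smooth factors; he asked whether these factors can be removed. We prove a statement which is global and involves no extra factors.

**Theorem 1.1.** *Let $Z$ be an affine scheme of finite type over $\overline{\mathbf Q}$. There is a flat family $\mathcal S\to Z$ of canonical models whose classifying map $Z\to\mathfrak M$ is an open and closed immersion. The family induces the universal deformation of each of its fibres.*

So the affine connected components of $\mathfrak M$ are exactly the connected affine schemes of finite type which can be defined over $\overline{\mathbf Q}$.

**Corollary 1.2.**

1) *Every connected finite simplicial complex is homotopy equivalent to a connected component of $\mathfrak M(\mathbf C)$. In particular every finitely presented group is the fundamental group of a component.*

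2) *Every connected quasi-projective variety over $\overline{\mathbf Q}$ is the base of an affine space bundle whose total space is a connected component of $\mathfrak M$.*

3) *The spectrum of every finite local $\overline{\mathbf Q}$-algebra is a connected component of $\mathfrak M$.*

*Remark* 1.3. Our canonical models have singularities of type $A_k$, and the scheme structure is that of the moduli space of canonical models. Some singular members are unavoidable, because a smooth canonically polarized family over $\mathbf A^1$ is isotrivial [V-Z]. Vakil's surfaces are smooth and his theorem holds over $\mathbf Z$, so neither theorem contains the other.

Here is the idea of the construction. On a ruled surface over a curve $C$ we take two sets of sections, each consisting of pairwise disjoint ones, and move the second set by a Möbius transformation depending on $z\in Z$. Three sections never meet. Hence a suitable covering has only $A_k$ singularities, however high the tangencies are. This is what allows $z$ to run through the whole of $Z$.

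The remaining work excludes all other deformations. The equations of $Z$ become conditions on jets at finitely many points of $C$. The curve is rigid by Belyi's theorem, a device used in [D-D-H], [E-V] and [B-C-G], and related to the triangle curves of [Cat3]. The required contacts between sections are enforced by roots at the nodes of singular fibres, as in the theory of twisted stable maps [A-V].

We work over $\mathbf C$, but all our choices are algebraic. Throughout, $R$ denotes a local Artinian $\mathbf C$-algebra.

## 2. A curve carrying the equations

We begin with two general position lemmas.

**Lemma 2.1.** *Let $M$ be a line bundle of degree $d$ on a curve $F$ of genus $g$, with $0\le d\le g$. At most $(3gN^2)^d$ of the $N^{2g}$ points $\eta\in{\rm Pic}(F)[N]$ satisfy $h^0(M\otimes\eta)>0$.*

*Proof.* These points lie on a translate of $W_d$, which has dimension $d$ and degree $\Theta^d\cdot W_d\le g^d$. The $N$-torsion is the base locus of a linear system of class $3N^2\Theta$. Apply Bézout's theorem. □

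**Lemma 2.2.** *There is a set $B\subset\mathbf P^1(\overline{\mathbf Q})$ of 40 points, with $\infty\in B$ and $0\notin B$, such that:*

- *no nontrivial projectivity preserves $B$;*
- *no orbifold $\mathbf P^1$ having 63 cone points of order 2, which include $B$, covers another orbifold with degree $\geq 2$.*

*Proof.* The orbifold has $-\chi=59/2$. If it properly covers one with $c$ cone points, then $c/2-2\le 59/4$, so $c\le33$. There are finitely many topological types of such coverings, each with at most 30 moduli. Since $B$ has 37 moduli, a general $B$ will do. □

Fix such a set $B$. By adding variables and using $4ab=(a+b)^2-(a-b)^2$, we may assume that $Z\subset\mathbf A^n$ is defined by equations
$$\ell_k(z)^2=\ell'_k(z)+c_k. \tag{1}$$
Here $c_k$ is a constant, and $\ell_k,\ell'_k$ are linear forms, which we also view as vectors.

Consider the weighted projective space with coordinates
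$$u,\ v,\ U,\ V,\ W_1,\dots,W_{2n},\ E\quad\text{of weights}\quad 29,\ 21,\ 319,\ 290,\ 161,\dots,161,\ 320.$$
Its singular locus has codimension at least 2. On it we have the rational functions
$$\rho=v^{29}/u^{21},\qquad q_0=U/u^{11},\qquad r_0=V/u^{10},\qquad f_i=v^2W_i/u^7 .$$

*Definition* 2.3. The *special arcs* are the following, taken modulo $t^{n+13}$. First come arcs with $u=t$, $v=1$, $V=-1$:

- (a) $U=1$, $W=0$;
- (b) $U=1$, $W=(t^4e_i,\,t^5e_i)$, for each standard basis vector $e_i$, $i\le n$;
- (c) $U=1+c_kt^8$, $W=(\ell_k+t^4\ell'_k,\ t\ell_k)$, for each equation (1).

Then come arcs with $u=1$, $v=t$:

- (d) $U=0$, $V=1+t$, $W=0$, whose centre we call $p_0$;
- (e) $U=b+t$, $V=2$, $W=(t,t^2,\dots,t^n,0,\dots,0)$, with centre $p_b$, for each finite $b\in B$.

On each arc $E$ is a nonzero constant, chosen so that the centres are distinct. The centres are smooth points of the ambient space.

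Let $C_0$ be a general complete intersection curve containing the arcs, cut out by forms of large and divisible degrees. By Bertini's theorem [A-K] it is smooth and connected, and it misses the singular locus. The divisors $D_\infty={\rm div}(u)$ and $D_0={\rm div}(v)$ on $C_0$ are reduced and disjoint.

We call their points *special* if they are centres of arcs, and *ordinary* otherwise. Let $D^*$ be the sum of the special points of $D_\infty$.

**Lemma 2.4.**

1) *At the ordinary points of $D_\infty$, the forms $U$, $V$ and $UV+v^{29}$ do not vanish. At the ordinary points of $D_0$, we have $q_0\notin B$ and $r_0\ne0,1$.*

2) *The functions $1,r_0,f_1,\dots,f_{2n}$ are a basis of $H^0(10D_\infty)$. Together with $q_0$ they are a basis of $H^0(11D_\infty)$.*

3) $h^0(11D^*)=1$.

*Proof.* Away from the arcs, $C_0$ misses any given locus of codimension 2. This gives 1).

The sections of $\mathcal O(d)$ on a complete intersection are restrictions of forms [Dol], and in low degree there are no relations. The monomials of degree $290$ are $u^{10}$, $V$, $u^3v^2W_i$. Those of degree $319$ are $u^{11}$, $U$, $uV$, $u^4v^2W_i$. This gives 2).

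Finally $K_{C_0}=\mathcal O(d)$ with $d$ large, so its sections surject onto the fixed finite scheme $11D^*$. This gives 3) by Riemann–Roch. □

For $z\in\mathbf A^n$ put
$$q_z=q_0+\sum_{i=1}^n z_if_i,\qquad r_z=r_0+\sum_{i=1}^n z_if_{n+i}.$$
The terms involving $z$ vanish doubly on $D_0$, and do not affect the leading coefficients along $D_\infty$.

**Lemma 2.5.** *Let $q=\lambda q_0+\kappa r_0+\alpha\cdot f$ and $r=\lambda' r_0+\alpha'\cdot f+\phi$ have coefficients in a $\mathbf C$-algebra, and assume $r(p_0)=1$. Then $qr/\rho\equiv-1 \pmod{t^{11}}$ at all points of $D^*$ if and only if $(q,r)=(q_z,r_z)$ for a solution $z$ of* (1). *In this case the congruence holds modulo $t^{12}$.*

*Proof.* On the arcs (a), (b), (c) we have
$$-qr/\rho=(\lambda U-\kappa t+t^4\alpha\cdot W)\,(\lambda'-\phi t^{10}-t^3\alpha'\cdot W).$$
Arc (a) gives $\lambda\lambda'=1$ and $\kappa=\phi=0$. Then $r(p_0)=1$ gives $\lambda=\lambda'=1$.

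On the arcs (b), the product is congruent modulo $t^{11}$ to
$$1-t^7\alpha'_i+t^8(\alpha_i-\alpha'_{n+i})+t^9\alpha_{n+i}.$$
So $\alpha=(z,0)$ and $\alpha'=(0,z)$, and the product is then $1+O(t^{16})$.

On the arcs (c), the product is now $1+t^8\big(\ell'_k(z)+c_k-\ell_k(z)^2\big)+O(t^{12})$. □

We next replace $C_0$ by a covering, and construct three functions $\beta,\psi,\delta$ on it.

**The curve $C_1$.** Put $s=\rho^2$. Let $H$ be the double cover of the $s$-line branched at $\infty$ and at 39 general algebraic points. It has genus 19; let $o$ be its point at infinity. Let $C_1$ be the normalized fibre product of $C_0$ and $H$ over the $s$-line.

The double cover $C_1\to C_0$ is unramified over $D_0\cup D_\infty$. Half of its branch divisor has degree $819\deg D_\infty$. Hence $H^0(11D_\infty)$ is the same on both curves, and on $C_1$ we have $\deg (11D_\infty)<g(C_1)$. The map $C_1\to H$ has ramification index 21 at the points of $D_\infty$, which form the fibre over $o$.

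**The functions $\beta$ and $\psi$.** Choose a finite set $Q\subset H(\overline{\mathbf Q})$, on which $s\ne0,\infty$, such that the classes $[p-o]$, $p\in Q$, generate a Zariski dense subgroup of ${\rm Pic}^0(H)$. This is possible because every nonzero abelian variety over $\overline{\mathbf Q}$ has a nontorsion point.

Belyi's argument [Bel] yields a polynomial $P$ whose finite critical values lie in $\{0,1\}$, and which maps a given finite set of algebraic numbers into $\{0,1\}$. After replacing $P$ by $4P(1-P)$, it vanishes on that set. We take the set formed by $0$, $s(Q)$ and the finite critical values of $s$ on $C_1$.

Then $\beta=P(s)$ is branched only over $0,1,\infty$. Let $\psi$ be the lowest-degree term of $P(s)$. The quotient $\psi/\beta$ is $1+O(t^2)$ on $D_0$, and vanishes to order at least 42 on $D_\infty$.

**The set $A$ and the function $\delta$.** The Zariski closure of a subsemigroup of an algebraic group is a subgroup. So there is an effective divisor $E_Q$ of odd degree, supported on $Q$, and a function $\omega$ on $H$ with
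$${\rm div}\,\omega=E_Q+h_1+\dots+h_{19}-2k_1o,$$
where $h_1+\dots+h_{19}$ is as general as we wish. We require that $h^0(\sum h_i)=1$, and that
$$A=\{0,1,\infty,\beta(h_1),\dots,\beta(h_{19})\}$$
have 22 elements. Put
$$\Pi(\beta)=\prod_{a\in A\setminus\infty}(\beta-a),\qquad \delta={\rm const}\cdot\frac{\rho\, s^{\,k_1+21\deg P}}{\omega\,\Pi(\beta)} .$$
The constant is chosen so that $\delta/\rho$, which is a function on $H$, takes the value 1 at $o$. Then $\delta=\rho\,(1+O(t^{21}))$ on $D_\infty$, and $\delta$ vanishes to some order $K\geq 29$ on $D_0$.

**The curve $C$.** Let $C\to C_1$ be a connected étale cover on which $H^0(11D_\infty)$ is still unchanged. By Lemma 2.1 there are such cyclic covers of every large prime degree. So $g(C)$ can be made arbitrarily large; we fix the cover in Section 4.

We keep the same names for functions and divisors pulled back to $C$. The points of $T=\beta^{-1}(A)$ are called *marks*, and $C^\circ=C\setminus T$. The set $T$ contains $D_0\cup D_\infty$, and $\psi,\delta$ are units on $C^\circ$. The number of marks is even, since on $C_1$ the set $T$ is stable under the covering involution and contains its fixed points.

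## 3. Sixty-three sections

On $C^\circ\times Z\times\mathbf P^1$ we use three fibre coordinates $x,w,y$, related by
$$w=\frac{\psi}{x-\beta},\qquad y=q+\frac{\delta}{w+r},\qquad (q,r)=(q_z,r_z). \tag{2}$$
We consider the 22 sections $x=a$ for $a\in A$, the section $\Sigma$ given by $x=\beta$, and the 40 sections $y=b$ for $b\in B$. We denote sections by their labels, writing $\infty_A$ and $\infty_B$ for the two labels $\infty$. Observe that $y=q$ on $\Sigma$, and that $w=-r$ on $\infty_B$.

Over each mark we insert a chain of rational curves. Let $t$ be a local parameter at the mark, $a$ the value of $\beta$, and $m$ its ramification index. Put $x_1=(x-a)/t^m$, or $x_1=t^mx$ if $a=\infty$. The table lists coordinates on the successive components and, in the same order, the sections meeting them.

| Type | Mark | Coordinates | Sections |
|---|---|---|---|
| 1 | outside $D_0\cup D_\infty$ | $x;\ x_1;\ y$ | $A\setminus a,\ \infty_B$; $\ a$; $\ \Sigma,\ B\setminus\infty_B$ |
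| 2 | ordinary in $D_0$ | $x;\ x_1;\ y$ | $A\setminus 0$; $\ 0,\Sigma$; $\ B$ |
| 2′ | over $p_0$ | $x;\ x_1;\ (w+r)/t;\ y$ | $A\setminus 0$; $\ \Sigma$; $\ 0$; $\ B$ |
| 2″ | over $p_b$ | $x;\ x_1;\ (y-b)/t;\ y$ | $A\setminus 0$; $\ 0,\Sigma$; $\ b$; $\ B\setminus b$ |
| 3 | ordinary in $D_\infty$ | $x;\ x_1;\ t^{10}w;\ y$ | $A\setminus\infty_A$; $\ \infty_A$; $\ \Sigma,\infty_B$; $\ B\setminus\infty_B$ |
| 4 | in $D^*$ | $x;\ x_1;\ y$ | $A\setminus\infty_A$; $\ \infty_A$; $\ \Sigma,\ B$ |

In type 1 the last two components are identified when $\omega$ is a unit at the mark.

To verify the table, write $\sim$ for equivalence under ${\rm PGL}_2(\mathcal O_Z[[t]])$.

- In type 1, $x\sim w$, $x_1\sim t^mw$ and $y\sim t^kw$, where $k=-{\rm ord}\,\delta=m+{\rm ord}\,\omega$.
- In types 2, 2′, 2″, $x_1\sim w$ and $y\sim(w+r)/t^K$. On the second component the section $0$ is at $w=-1$, the preceding node at $w=0$, and the following node at $w=-r$. The last node is at $y=q$. Now use Lemma 2.4 and the arcs (d), (e).
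- In types 3 and 4, $x_1\sim(\beta/\psi)w$.
- In type 3, $t^{10}w\sim t^{11}y$. On the third component the nodes are at $0$ and $-t^{10}(r+\delta/q)$, while $\infty_B$ is at $-t^{10}r$. These three points are distinct by Lemma 2.4.
- In type 4, $y$ is obtained from $w/t$ by the matrix
$$\begin{pmatrix}t^{11}q& t^{10}(qr+\delta)\\ t^{11}&t^{10}r\end{pmatrix}.$$
By Lemma 2.5 this matrix is regular, invertible, and diagonal modulo $t$. The last node is therefore at $y=0\notin B$.

We obtain the following.

**Proposition 3.1.** *There is a flat family $X\to C\times Z$ of nodal curves of genus 0, smooth over $C^\circ$, with 63 sections avoiding the nodes. Each node has a local equation $\xi\xi'=t^j$, where the* thickness *$j$ does not depend on $z$ or on the cover $C\to C_1$. Moreover:*

1) *The sections in $A\cup\{\Sigma\}$ are pairwise disjoint, and so are those in $B$.*

2) *Every inner component of a chain meets a section. At most one section of $A$ misses the first component, and at most one section of $B$ misses the last.*

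3) *For each $a\in A$ there is a mark over which $x$ contracts the last component to $a$. For each $b\in B$ there is a mark over which $y$ contracts the first component to $b$.*

By 3), for every $z$ the function $x$ is nonconstant on each section of $B$, and $y$ is nonconstant on each section of $A$. Both are nonconstant on $\Sigma$. In particular the 63 sections are generically distinct.

**Proposition 3.2.** *Let $z_0\in Z(\mathbf C)$. Consider a deformation $X_R\to C_R$ of $X_{z_0}\to C$, together with its marks and sections. Assume that every node retains an equation $\xi\xi'=t^j$, with $t$ an equation of the deformed mark. Then $(C_R,T_R)$ is the trivial deformation, and over $C^\circ$ the configuration is isomorphic to the one defined by a point $z\in Z(R)$ lifting $z_0$.*

*Proof.* By hypothesis, passing from one component to the next is an elementary transformation of order $t^j$, centred on any section which goes on beyond the node between them.

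*Step* I. *The curve is constant.* Contract every chain to its first component. The sections of $A$ remain disjoint, so they become constants $a_R$ for a coordinate $x$. We normalize three of them to $0,1,\infty$. The section $\Sigma$ becomes a map $\beta_R:C_R\to\mathbf P^1_R$.

The first thickness at each mark is $m$. So $\beta_R-a_R$ is a unit times $t^m$, with the usual modification at $\infty$. Thus $\beta_R$ is branched only over $0,1,\infty$, with the original ramification indices, and $(C_R,\beta_R)$ is the trivial deformation. The marks over $0,1,\infty$ are constant, and the others are the points of $\beta^{-1}(a_R)$.

Contracting instead to the last components gives a coordinate $y$ in which the sections of $B$ are constants $b_R$, with $\infty_B$ at infinity. Since $\Sigma$ and $\infty_B$ are disjoint outside the marks, formula (2) holds with functions $q,r,\delta_R$. They are regular outside the marks, and $\delta_R$ is a unit there.

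*Step* II. *Behaviour at the marks.* In type 1 we follow $\Sigma$, and see that $t^kw$ is a coordinate on the last component. Hence $q,r$ are regular and $t^k\delta_R$ is a unit.

In types 2, 2′, 2″ we follow $\Sigma$ and then $\infty_B$. We get $x_1\sim w$ and $y\sim(w+r)/t^K$. Hence $q,r$ are regular and $\delta_R/t^K$ is a unit. The sections which go one step further give
$$r(p_0)=1,\qquad b_R=q(p_b).$$

In type 3 we follow $\Sigma$ from the first component and $\infty_B$ from the last. We get $t^{10}w\sim t^{11}y$, so $t^{11}q$, $t^{10}r$ and $t^{21}\delta_R$ are units.

In type 4, $y$ is obtained from $w/t$ by an invertible matrix $\begin{pmatrix}c_1&c_2\\ c&c_3\end{pmatrix}$, where $c_1,c_3$ are units and $c$ lifts $t^{11}$. Therefore
$$q=c_1/c,\qquad r=tc_3/c,\qquad \delta_R={\rm unit}\cdot t/c^2,\qquad (qr+\delta_R)/r=c_2/c_3. \tag{3}$$

*Step* III. *The points $a_R$ and the divisors $c=0$ are constant.* Let $\Pi_R$ be formed with the $a_R$, and put
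$$\varphi=\frac{\delta_R\,\Pi_R(\beta)}{\delta\,\Pi(\beta)} .$$
By Step II its divisor has two parts. One is the pull-back from $H$ of $\sum(h_i-h_{i,R})$, where $h_{i,R}$ is the deformation of $h_i$ determined by $a_R$. The other is twice the difference between $11D^*$ and the divisor $c=0$. It suffices to show that $\varphi$ is constant.

By induction on the length of $R$, we may assume that $\varphi=1+\varepsilon\varphi_1$ with $\varepsilon$ in the socle. Then $\varphi_1$ has at most simple poles over the $h_i$, with principal parts pulled back from $H$, and poles of order at most 11 on $D^*$.

As $11<21$, the trace of $\varphi_1$ on $H$ is regular at $o$. It lies in $H^0(\sum h_i)=\mathbf C$, so the principal parts over the $h_i$ vanish. Hence $\varphi_1\in H^0(11D^*)=\mathbf C$.

*Step* IV. We can now rescale $y$ so that $\delta_R=\delta$. We have
$$q\in H^0(11D_\infty)\otimes R,\qquad r\in H^0(10D_\infty)\otimes R .$$
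Translate $y$ so that $q$ has no constant term in the basis of Lemma 2.4. The last equality in (3) gives $qr/\rho\equiv-1\pmod {t^{11}}$ on $D^*$. By Lemma 2.5, $(q,r)=(q_z,r_z)$ with $z\in Z(R)$. Finally $b_R=q_z(p_b)=b$. □

**Lemma 3.3.** *Let $z,z'\in Z(R)$. Suppose that their configurations are isomorphic over the generic point of $C$, allowing an automorphism $\sigma$ of $C$ and a permutation of the sections. Then $z=z'$.*

*Proof.* The image of $B$ consists of 40 sections with constant cross ratios, and at least 17 of them belong to $B$. So $y$ is constant on all of them, and the image is $B$. By Lemma 2.2 the isomorphism preserves $y$.

Among the other 23 sections, $\Sigma$ is the only one whose removal leaves constant cross ratios. So $\Sigma$ is preserved, and $q_z=q_{z'}\circ\sigma$.

Now $D_\infty$ is the polar set of $q$, while $D_0$ is the set of points where $y$ takes one and the same finite value on all of $A\cup\{\Sigma\}$. Hence $\sigma$ preserves both sets, and $\sigma^*\rho$ is a constant multiple of $\rho$. Also $\sigma$ permutes the points over $p_b$, since these are the points of $D_0$ where $q=b$.

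Near such a point $\rho=t^{29}$, so $\sigma^*t=c't$ for a constant $c'$. By arc (e),
$$q_z=b+t+\sum_i z_it^{i+2}+O(t^{n+3}).$$
Comparing coefficients gives $c'=1$, and then $z=z'$. □

## 4. The surfaces and their deformations

Let $F_1$ and $F_2$ be the double covers of the $x$-line and the $y$-line branched over $A$ and $B$. They have genera 10 and 19. On any covering of these lines, $\mathcal O(1)$ denotes the pull-back of $\mathcal O_{\mathbf P^1}(1)$. Choose disjoint subsets of $A\setminus\infty$ with 7 and 8 elements, and let $A_1(x)$, $A_2(x)$ be the monic polynomials having them as roots.

**Lemma 4.1.** *For every large prime $N$ there are $N$-torsion points $\eta_0,\eta_1$ on ${\rm Pic}(F_1)$ and $\eta_2$ on ${\rm Pic}(F_2)$ with the following properties. Here $\hat F_i\to F_i$, $i=1,2$, is the étale cyclic cover defined by $\eta_i$.*

1) *For $c\notin A$, the cover of $F_1$ defined by $\eta_0$, $\eta_1$, $\sqrt{A_2(x)}$ and $\sqrt{(x-c)A_1(x)}$ has $h^0(\mathcal O(2))=3$.*

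2) *We have $h^0(\hat F_2,\mathcal O(2))=3$.*

3) *There are line bundles $\mathcal N_i$ on $\hat F_i$ with $\mathcal N_i^N\cong\mathcal O(1)$, such that $h^0(\mathcal N_2^k(1))=0$ for $0<k<N$.*

*Proof.* In 1), the square roots define a $(\mathbf Z/2)^3$-cover of $\mathbf P^1$. Each of its nontrivial characters is branched in at least 8 points, so this cover has $h^0(\mathcal O(2))=3$.

The remaining summands are the spaces $H^0(F_1,M\otimes\eta_0^i\eta_1^j)$ with $(i,j)\not\equiv0$ modulo $N$. Here $M$ runs through four line bundles of degree 3 or 4, which do not depend on $c$. By Lemma 2.1 the proportion of bad pairs $(\eta_0,\eta_1)$ is at most $4N^2(30N^2)^4/N^{20}<1$. Assertion 2) is proved in the same way.

On $\hat F_i$ the bundle $\mathcal O(1)$ has degree $2N$, so it has $N$-th roots. The genus of $\hat F_2$ is $18N+1$, so there are $N^{36N+2}$ choices of $\mathcal N_2$. For fixed $k$, the bundles $\mathcal N_2^k(1)$ fill a coset of the $N$-torsion, and have degree less than $4N$. By Lemma 2.1 at most $N\cdot N^{16N}$ choices are bad. □

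Fix such a prime $N$, larger than all the thicknesses. Let $F_0\to F_1$ be the étale cyclic cover of degree $2N$ defined by $\eta_0$ and $\sqrt{A_2(x)}$. Let $\tilde C\to C$ be a cyclic cover of degree $2N$, totally ramified over $T$ and unramified elsewhere. It exists because $|T|$ is even: assign weights $\pm1$ with sum zero to the marks.

Over $C^\circ\times Z$, the matrices in (2) give an isomorphism $h:x^*\mathcal O(1)\to y^*\mathcal O(1)$.

*Definition* 4.2. We let $\tilde{\mathcal S}\to X$ be the compositum of the following coverings:

- $\tilde C\to C$;
- the pull-backs of $F_0$ and $\hat F_1$ by $x$, and of $\hat F_2$ by $y$;
- the double cover defined by $\sqrt{(x-\beta)A_1(x)}$;
- the cyclic cover $\bigoplus_{k=0}^{N-1}\mathcal N_1^{-k}\otimes\mathcal N_2^{k}$ defined by $h$.

The group $\mu_{2N}$ acts on $\tilde{\mathcal S}$ through its diagonal action on $\tilde C\times F_0$. We put $\mathcal S=\tilde{\mathcal S}/\mu_{2N}$.

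Since $Z$ need not be normal, we specify the compositum by local equations. Let $\gamma,\gamma'$ be equations of the sections through a point of $X$; there are at most two. Every radicand is a unit times a monomial in $t,\gamma,\gamma'$, or in $t,\xi,\xi'$ at a node. Up to an étale cover, we adjoin $\tilde t=t^{1/2N}$ over a mark, together with $\sqrt\gamma,\sqrt{\gamma'}$ at a smooth point of the fibre. At a node of thickness $j$ we adjoin $\tilde t$ and
$$\xi_1=\xi^{1/e},\qquad \xi_1'=\xi'^{\,1/e},\qquad\text{with}\quad \xi_1\xi_1'=\tilde t^{\,2Nj/e}. \tag{4}$$
Here $e$ is the order of the monodromy around the node. These formulas commute with base change, and over each point of $Z$ they give the normalization.

It is essential that **$e$ equals $N$ or $2N$ at every node**. To see this, factor $h$ into the comparison maps between consecutive coordinates of the chain. At a given node, the factor belonging to that node is $\xi^{\pm1}$ times a power of $t$ and a unit. The other factors are powers of $t$ times units. So the $N$-th root of $h$ ramifies there.

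**Proposition 4.3.** *The morphism $\tilde{\mathcal S}\to\tilde C\times Z$ is a family of stable curves, and $\mathcal S\to Z$ is a flat family of canonical models. For every $z$, a general fibre $\Phi$ of $S_z\to C$ is a connected cover $\pi:\Phi\to\mathbf P^1$ of degree $16N^4$. It is ramified with index 2 at every point over the 63 sections, and*
$$h^0(\Phi,\pi^*\mathcal O(2))=3. \tag{5}$$

*Proof.* Where two sections meet, the local equation is $(\sqrt\gamma)^2-(\sqrt{\gamma'})^2=$ a function on the base. Together with (4), this shows that the fibres are nodal. They are stable by Proposition 3.1, 2).

So each surface $\tilde S_z$ has only $A_k$ singularities and, as $g(\tilde C)\ge2$, an ample canonical divisor. The same holds for $S_z$, because $\mu_{2N}$ acts freely on $F_0$, hence on $\tilde S_z$.

For (5), write $\pi_*\mathcal O_\Phi=\bigoplus_k\mathcal A_k\otimes\mathcal B_k$. Here $\mathcal A_k$ is the direct image of $\mathcal N_1^{-k}$ from the curve in Lemma 4.1, 1), and $\mathcal B_k$ is the direct image of $\mathcal N_2^k$.

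For $k>0$, the line bundle summands of $\mathcal A_k$ have degree $\le-1$, and those of $\mathcal B_k$ have degree $\le-2$. Each of $\mathcal A_0,\mathcal B_0$ is the sum of $\mathcal O$ and of summands of degree $\le-3$. This proves (5), and hence connectedness. □

The genus of $\Phi$ depends only on $N$. We now choose the cover $C\to C_1$ so that
$$g(C)>g(\Phi). \tag{6}$$

Fix $z\in Z(\mathbf C)$ and drop it from the notation. All points of $\tilde S$ over a given point of $X$ define the same abelian extension of its completed local ring. So the Galois closure $S'$ of $\tilde S\to X$ is étale over $\tilde S$, and over $S$.

Let $\Gamma$ be the Galois group, and write $S=S'/\Gamma_S$. The Stein factorization $S'\to C'$ of the map to $C$ is a nonisotrivial family of stable curves. Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $C'$. Since $\Phi$ is connected, $\Gamma_S\Gamma_0=\Gamma$.

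We shall use the persistence of irrational pencils (cf. [Ran]). Let $\varphi:Y\to G$ be a fibration with connected fibres from a canonical model onto a curve of genus $\geq2$. Then every infinitesimal deformation of $Y$ maps to a unique deformation of $G$. Indeed, $H^0(T_G)=0$, and the obstructions lie in $H^0(T_G\otimes R^1\varphi_*\mathcal O_Y)$, which vanishes by Fujita's semipositivity theorem [Fu].

**Proposition 4.4.** *Every $\Gamma_S$-invariant first order deformation of $S'$ is $\Gamma$-invariant.*

*Proof.* By persistence, deformations of $S'$ are deformations of the moduli map from $C'$ to the stack of stable curves, with $C'$ allowed to vary. Let $\mathcal E$ be the pull-back of the tangent bundle of that stack. Write $\mathcal E=\mathcal E^{\Gamma_0}\oplus\mathcal E^\perp$. The space of first order deformations is
$$H^0(\mathcal E^{\Gamma_0}/T_{C'})\oplus H^0(\mathcal E^\perp).$$
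On the first summand, $\Gamma_S$-invariance implies $\Gamma$-invariance. So let $\kappa\in H^0(\mathcal E^\perp)$ be $\Gamma_S$-invariant. It gives a deformation $\tilde S_\varepsilon$ of $\tilde S$ over the undeformed curve $\tilde C$.

We shall show that on a general fibre $\Phi$ it comes from moving the 63 branch points. Then $\kappa$ is generically $\Gamma_0$-invariant, and hence zero.

Let $G_1$ and $G_2$ be the Stein factorizations of $x$ and $y$ on $\tilde S$. They dominate $F_1$ and $F_2$. Their branch points are constant and are among those of $\Phi$. So they are branched exactly over $A$, respectively $B$, with all indices equal to 2. By persistence, $\tilde S_\varepsilon$ maps to deformations $G_{i,\varepsilon}$.

*Step* I. *The maps $G_i\to\mathbf P^1$ extend to $G_{i,\varepsilon}$.*

The obstructions lie in $H^1(G_i,\mathcal O(2))$. On a general fibre, both pull back to the obstruction to extending $\pi$.

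Identify the two lines by (2). The two coverings have disjoint branch loci, so the trace zero parts of their structure sheaves are independent direct summands of $\pi_*\mathcal O_\Phi$. Since $H^1(\mathbf P^1,\mathcal O(2))=0$, both obstructions vanish.

We thus get extensions $x_\varepsilon,y_\varepsilon$ of $x,y$ to $\tilde S_\varepsilon$. On the generic fibre they are two extensions of $\pi$. By (5) they differ by a vector field $\vartheta$ on $\mathbf P^1$, with coefficients in $\mathbf C(\tilde C)$.

*Step* II. *The critical values over a point of $A$, or of $B$, do not separate.*

At a point $p\in G_1$ over $a$ we can write $x_\varepsilon=a+\varepsilon\nu_p+\zeta^2$; for $a=\infty$ use $1/x$. By Proposition 3.1, 3), there is a mark over which $x$ contracts the last component $L$ to $a$. Some component $L_p$ of the fibre of $\tilde S$ lies over $L$ and is contracted to $p$.

Trivialize $\tilde S_\varepsilon$ over $\tilde C$ near the generic point of $L_p$. Write $x_\varepsilon=x+\varepsilon x'$ and $y_\varepsilon=y+\varepsilon y'$, with $x',y'$ regular there. Then
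$$\vartheta=\Big(x'-y'\,\frac{\partial x}{\partial y}\Big)\frac{\partial}{\partial x}.$$
On $L_p$ we have $x'=\nu_p$ and $\partial x/\partial y=0$. So the coefficient of $\vartheta$ restricts to the constant $\nu_p$ on $L_p$. That coefficient is a function on $X\times_C\tilde C$, so its restriction to $L$ does not depend on $p$. Hence neither does $\nu_p$.

The same argument applies to $B$, with $x$ and $y$ exchanged.

*Step* III. *The critical values over $\Sigma$ do not separate.*

Let $G_1'$ be the Stein factorization of $x$ on $S'$. It is Galois over $\mathbf P^1$ and étale over $G_1$. By Step II its deformation comes from moving the points of $A$, so it is $\Gamma$-invariant. But it is the image of $\kappa$ under an equivariant map, and $\kappa$ has average zero. So this deformation is trivial, and so is that of $G_1$.

Hence $\tilde S\to\tilde C\times G_1$ deforms with fixed target, and we may take $x_\varepsilon$ to be induced by this map.

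On $\tilde C$ all local degrees of $\beta$ over $A$ are even. So the preimage of $\Sigma$ in $\tilde C\times G_1$ is locally a union of graphs $\zeta=\zeta(\tilde t)$. Let $\tilde\Sigma\subset\tilde S$ be the ramification curve over $\Sigma$, with local equation $\theta=\sqrt\gamma$.

Near a point of $\tilde\Sigma$, the equation of the corresponding graph pulls back to $\theta^2k$ for some function $k$. On $\tilde S_\varepsilon$ it pulls back to $\theta_\varepsilon^2k_\varepsilon+\varepsilon\nu$, for any lifts $\theta_\varepsilon,k_\varepsilon$. The restriction of $\nu$ to $\tilde\Sigma$ does not depend on the lifts. These restrictions glue to a regular section of the pull-back of $T_{G_1}$, which measures the displacement of the critical values.

Every component of $\tilde\Sigma$ dominates $G_1$, and $g(G_1)\geq2$. So this section is zero.

Thus on a general fibre $\pi$ extends, and its critical values move together over each of the 63 branch points. This is what we had to show. □

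**Proposition 4.5.** *The natural map from the completion $\hat Z$ of $Z$ at $z$ to the universal formal deformation space ${\rm Def}(S)$ is an isomorphism.*

*Proof.* As $S'\to S$ is étale, ${\rm Def}(S)={\rm Def}(S')^{\Gamma_S}$. Embed ${\rm Def}(S')$ equivariantly in its tangent space. Proposition 4.4 then gives
$${\rm Def}(S)={\rm Def}(S')^{\Gamma}.$$

Let $S'_R\to C'_R$ be a $\Gamma$-equivariant deformation, and let $X_R\to C_R$ be its quotient. Linearizing the stabilizers, we see that the quotient is a family of nodal curves. The fixed loci of the inertia groups give the deformed marks and sections.

At a node (4), the equation becomes $\xi_1\xi_1'=g(\tilde t)$. Up to a unit, $g$ is a Weierstrass polynomial of degree $2Nj/e$. This degree is less than $2N$, because $e\ge N>j$. The stabilizer preserves the ideal $(g)$, and it acts on $\tilde t$ through the whole of $\mu_{2N}$. Therefore the polynomial is $\tilde t^{\,2Nj/e}$, and the node of $X_R$ has equation $\xi\xi'=t^j$.

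Proposition 3.2 and Lemma 3.3 now define a map ${\rm Def}(S)\to\hat Z$. Its composition with $\hat Z\to{\rm Def}(S)$ is the identity of $\hat Z$.

This map is injective on tangent spaces. Indeed, if the resulting point of $Z$ is constant, then so are $(C,T)$ and the configuration over $C^\circ$. So $C'$ is undeformed, and the deformation is a section of $\mathcal E$ which vanishes generically, hence everywhere.

It follows that ${\rm Def}(S)\to\hat Z$ is a closed immersion with a section, and therefore an isomorphism. □

## 5. Theorems, and consequences

By Proposition 4.5, the map from $Z$ to the moduli stack of canonical models is étale. We still need two global statements.

**Theorem 5.1.** *If $z,z'\in Z(R)$ and $S_z\cong S_{z'}$ over $R$, then $z=z'$.*

*Proof.* Look first at the closed fibres. The base of any pencil other than $S_z\to C$ is dominated by $\Phi$. So by (6) the isomorphism respects the fibrations over $C$, and induces an automorphism of $C$.

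A general fibre $\Phi$ is an orbifold covering of $\mathbf P^1$ with 63 cone points of order 2. This orbifold varies with the point of $C$, so at a very general point its Fuchsian group is not arithmetic. By Margulis' theorem [Mar], the commensurator of a nonarithmetic lattice is discrete. By Lemma 2.2 it is the group itself.

Hence isomorphisms between very general fibres descend to the orbifolds. So the given isomorphism descends to the ruled surfaces, and permutes the sections.

It therefore lifts to the Galois closures of the coverings $S\to X$, and conjugates their Galois groups. These closures are étale over $S$, so the lift extends over $R$. It still conjugates the groups, because the automorphism scheme of a family of canonical models is unramified. So the isomorphism descends over $R$, and Lemma 3.3 applies. □

**Theorem 5.2.** *Let $\mathcal Y\to\Delta$ be a family of canonical models over a smooth pointed curve $(\Delta,0)$. Suppose that over $\Delta\setminus0$ it is induced by a map $\tau\mapsto z(\tau)\in Z$. Then this map extends over $0$.*

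*Proof.* The threefold $\mathcal Y$ has rational singularities, and $g(C)>0$. So the rational map $\mathcal Y\dashrightarrow C$ is a morphism. Its restriction to $Y_0$ is nonconstant, since the class of a fibre is nonzero.

For general $p\in C$ the fibre of $Y_0$ over $p$ is smooth, so $\mathcal Y\to C\times\Delta$ is smooth over $(p,0)$. Thus the fibres of $S_{z(\tau)}$ over $p$ stay in a compact subset of the moduli space of smooth curves as $\tau\to0$.

The orbifolds which they cover then stay in a compact set as well. Otherwise these orbifolds would acquire arbitrarily short closed geodesics, and so would their covers of degree $16N^4$.

In particular $\Sigma$ stays away from $\infty_B$ in the coordinate $y$; that is, $q_{z(\tau)}(p)$ is bounded. This holds for all general $p$, and $f_1,\dots,f_n$ are linearly independent. So $z(\tau)$ is bounded. It extends to a map to $\mathbf A^n$, with values in the closed subscheme $Z$. □

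*Proof of Theorem* 1.1. The image of $Z$ in the moduli stack is an open substack. It is closed by Theorem 5.2, since a curve in the image lifts to $Z$ after a finite base change.

This substack is the quotient of $Z$ by the étale groupoid of isomorphisms between fibres. By Theorem 5.1 the source and target maps of the groupoid coincide. So the substack is a gerbe over $Z$, and its coarse moduli space is $Z$. The last assertion of the theorem is Proposition 4.5. □

*Proof of Corollary* 1.2. For 1), realize the complex as a union of faces of a standard simplex, and let $Z$ be the union of the complex affine spans of these faces. The spans cover $Z$ and the faces cover the complex. Both coverings have contractible nonempty intersections and the same nerve, so the two spaces are homotopy equivalent.

For 2), use Jouanolou's theorem [Jou] that every quasi-projective variety is the base of an affine space bundle with affine total space. Assertion 3) is a special case of Theorem 1.1. □

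*Remark* 5.3. The construction is defined over $\overline{\mathbf Q}$. Take for $Z$ a once-punctured elliptic curve with invariant $j$. Any Galois automorphism which moves $j$ moves the corresponding component. We recover in this way the faithfulness of the Galois action on connected components [B-C-G], [G-J]. For nonreal $j$ we get components without real points, as in [Cat3].

*Remark* 5.4. Two questions are left open. We do not know whether every connected projective scheme over $\overline{\mathbf Q}$ is a component of $\mathfrak M$; our proof of Theorem 5.2 uses that $Z$ is affine. Nor do we know whether $Z$ can be made the whole moduli space of complex structures on one differentiable 4-manifold, as happens for the moduli spaces described in [Cat3].
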